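# Minimal degrees of isogenies of abelian varieties over finite fields

Claude

*Autonomous unpublished manuscript*

**ABSTRACT.** Let $k$ be a finite field with $q$ elements. Let $A$ and $B$ be isogenous abelian varieties of dimension $g$ over $k$. We prove that there exists an isogeny $A\to B$ over $k$ of degree at most $(4g)^{16g}q^{g^2/2}$. No hypothesis is made on Newton polygons, endomorphism rings, or polarizations. For all $g$ and $q$ we construct pairs $(A,B)$ for which every isogeny $A\to B$ has degree at least $(4g)^{-18g}q^{g^2/2}$. Thus $g^2/2$ is the *exact exponent* in the effective form of Tate's isogeny theorem.

## 1. Introduction

Let $p$ be a prime, let $f$ be a positive integer, and let $k$ be the field with $q:=p^f$ elements. Abelian varieties and their homomorphisms are over $k$. Let $A$ be an abelian variety of dimension $g\ge 1$. Let $\pi$ be its Frobenius endomorphism, let $\bar\pi:=q/\pi$, and let $\beta:=\pi+\bar\pi$. The characteristic polynomial of $\pi$ has the form
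$$P(x)=x^gh(x+q/x),$$
where $h\in\mathbb Z[x]$ is monic of degree $g$ and has all its roots in $[-2\sqrt q,2\sqrt q]$. We call $h$ the *real Weil polynomial* of $A$.

Tate [Ta] proved that two abelian varieties with the same real Weil polynomial are isogenous. His theorem does not say how large the degree of an isogeny between them has to be. Over number fields, this question is the subject of the isogeny estimates of Masser and Wüstholz. In this paper we answer it over finite fields, up to a factor that depends only on $g$.

**1.1. Definition.** **(a)** For isogenous abelian varieties $A$ and $B$, let $\delta(A,B)$ be the least degree of an isogeny $A\to B$. Let $\delta(h)$ be the supremum of $\delta(A,B)$ over all pairs with real Weil polynomial $h$. Let $\delta(g,q)$ be the supremum over all isogenous pairs of dimension $g$.

**(b)** Suppose that $P$ is squarefree, i.e., that the roots $b_1,\dots,b_g$ of $h$ are distinct and different from $\pm2\sqrt q$. We put
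$$\Delta(h):=\operatorname{disc}(h)^2\prod_{i=1}^g(4q-b_i^2).$$
This is the absolute value of the discriminant of the order $\mathbb Z[\pi,\bar\pi]$.

**1.2. Basic Theorem.** *For all $g$ and $q$ we have the following four estimates.*

**(a)** *If $P$ is squarefree and has $s$ irreducible factors, then $\delta(h)\le s^{2g}\Delta(h)^{1/2}\le(2g)^{3g}q^{g^2/2}$.*

**(b)** *Let $h=h_0^\mu$ with $h_0$ irreducible. If $\pi^2\ne q$, then $\delta(h)\le(2g)^{14g}\Delta(h_0)^\mu$. If $\pi^2=q$, then $\delta(h)\le(2g)^{14g}(4q)^g$.*

**(c)** *We have $\delta(g,q)\le(4g)^{16g}q^{g^2/2}$.*

**(d)** *We have $\delta(g,q)\ge(4g)^{-18g}q^{g^2/2}$. If $q\ge196g^6$, then there exist isogenous ordinary abelian varieties $A$ and $B$ of dimension $g$ such that $\delta(A,B)\ge(28g)^{-g}q^{g^2/2}$.*

Parts (c) and (d) give an asymptotic formula which is uniform in both parameters.

**1.2.1. Corollary.** *We have $\big|\log\delta(g,q)-\frac{g^2}{2}\log q\big|\le18g\log(4g)$. In particular, $g^{-2}\log_q\delta(g,q)$ tends to $\frac12$ when $g+q$ tends to infinity.*

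**1.3. On literature.** Isogeny estimates over number fields are due to Masser and Wüstholz [MW]. They were made explicit and sharpened by Gaudron and Rémond [GR1], [GR2]; the second paper controls all isogenies in a class by the discriminant of a single endomorphism ring. For elliptic curves over function fields see [GP].

Over finite fields, the bound $\delta(1,q)=O(\sqrt q)$ is classical: it comes from Deuring's theory and the reduction of binary and quaternary quadratic forms. The related problem for polarized superspecial surfaces is studied in [KP] and [Ph]. To our knowledge, the order of magnitude of $\delta(g,q)$ was not known for any $g\ge2$.

The closest earlier result is Milne's formula [Mi] for the order of $\operatorname{Ext}^1(A,B)$. For squarefree $P$, it bounds by $\Delta(h)$ the *product* of the normalized covolumes of $\operatorname{Hom}(A,B)$ and $\operatorname{Hom}(B,A)$, which leads to the exponent $g^2$. Theorem 2.5 below bounds *each* of the two covolumes by $\Delta(h)^{1/2}$.

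Several of our tools have known sources.

- The flag argument of Lemma 2.2 is the one used for split affine Springer fibres in [KL].
- For curves over a field, Lemma 2.3 can be deduced from the irreducibility of the compactified Jacobian ([AIK], [Re]). We need it on a ramified arithmetic surface and we give a direct proof.
- Lemma 2.4.1 is a local form of Milne's formula.
- The minimal lattices of Lemma 2.4.2, and the number that appears there, come from [dJO], [Oo], and [Vi, Sect. 4]. The technique of combining an isogeny invariant with a computation on minimal $p$-divisible groups is used in [Va, Subsects. 3.5 and 3.6] to prove Traverso's formula.
- Lemma 2.6 adapts Higman's averaging argument [Hi].
- Covering arguments like the one of Subsection 3.2 appear in [Mc]. The expansion of short vectors in Subsection 3.3 is the method of Kazhdan and Margulis, as used in [TW].
- Bounding the gluing of two abelian varieties by a resultant is a method of Serre and of Howe and Lauter [HL].

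**1.4. On contents.** Section 2 studies the lattice $\operatorname{Hom}(A,B)$ one prime at a time. Most of the work is at $p$, where the cases $f=1$ and $f\ge2$ need different arguments. Section 3 combines these estimates with the geometry of numbers to prove the Basic Theorem.

## 2. Lattices of homomorphisms

Subsection 2.1 recalls Tate's theorems. Subsections 2.2 to 2.4 prove three local inequalities, which together give the covolume bound of Theorem 2.5. Lemma 2.6 replaces this bound when $P$ has multiple roots.

**2.1. Notations and Tate's theorems.** Let $W$ be the ring of Witt vectors of $k$ and let $\sigma$ be its Frobenius automorphism. The *realization* of $A$ at a prime $\ell\ne p$ is the Tate module $T_\ell(A)$. Its realization at $p$ is the contravariant Dieudonné module $\mathbb D(A)$, on which $\pi$ and $\bar\pi$ act as $F^f$ and $V^f$. We use the following facts (see [Ta] and [WM]).

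**(i)** We have $\operatorname{Hom}(A,B)\otimes\mathbb Z_\ell=\operatorname{Hom}_{\mathbb Z_\ell[\pi]}(T_\ell(A),T_\ell(B))$ for $\ell\neq p$, and $\operatorname{Hom}(A,B)\otimes\mathbb Z_p=\operatorname{Hom}_{W,F,V}(\mathbb D(B),\mathbb D(A))$.

**(ii)** An endomorphism has the same characteristic polynomial, and thus the same trace $\operatorname{Tr}$, on all realizations. For each prime $\ell$, the $\ell$-adic valuation of the degree of an isogeny is the length of its cokernel on the realizations at $\ell$.

**(iii)** The algebra $\operatorname{End}(A)\otimes\mathbb Q$ is semisimple with centre $\mathbb Q[\pi]$. If $P$ is squarefree, then it equals $\mathbb Q[\pi]$. If $P$ is the $m$-th power of an irreducible polynomial, then it is central simple of degree $m$ over $\mathbb Q(\pi)$ and it does not split at any real place.

When a prime $\ell$ is fixed, $v$ is the valuation of $\overline{\mathbb Q}_\ell$ with $v(\ell)=1$. Let $L$ be a finite extension of $\mathbb Q_\ell$ with ring of integers $O$. For two $O$-lattices $M$ and $N$ in the same $L$-vector space, let
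$$\chi(N,M):=v(\det y),\qquad\text{where } y \text{ is a linear map with } y(N)=M.$$
This number is additive in chains of lattices and is unchanged by extension of $L$. If $M\subseteq N$ and $O$ is $\mathbb Z_\ell$ or $W$, then it is the length $\operatorname{lg}(N/M)$.

Let $K$ be an étale $\mathbb Q_\ell$-algebra of dimension $n$. For a $\mathbb Z_\ell$-lattice $\mathcal H$ in $K$, let $\operatorname{vol}(\mathcal H):=\frac12v(\operatorname{disc}\mathcal H)$. If $K\otimes L=L^n$, then $\operatorname{vol}(\mathcal H)=\chi(O^n,\mathcal H\otimes O)$. If $K$ acts on the space that contains $M$ and $N$, we write
$$(N:M):=\{x\in K\mid xM\subseteq N\}.$$

**2.2. Lemma.** *Let $T\cong L^n$ be the algebra of diagonal matrices in $M_n(L)$. Let $\pi\in T$ have distinct non-zero entries $\alpha_1,\dots,\alpha_n$. Let $M$ and $N$ be $O$-lattices in $L^n$. Let $\mathcal L$ be an $O$-lattice in $M_n(L)$ which contains $\operatorname{Hom}_O(M,N)$ and satisfies $\pi\mathcal L\pi^{-1}=\mathcal L$. Then*
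$$\chi(O^n,\mathcal L\cap T)+\chi(N,M)\le\sum_{i<j}v(1-\alpha_i/\alpha_j).$$

*Proof:* Let $\mathfrak b$ and $\mathfrak n$ be the sets of upper triangular and of strictly upper triangular matrices in $\mathcal L$. Let $\mathfrak d\subset T$ be the lattice of diagonal parts of elements of $\mathfrak b$; thus $\mathfrak d=\mathfrak b/\mathfrak n$.

Both $M$ and $N$ have bases adapted to the standard flag. Let $M_i,N_i\subset L$ be their graded pieces. Then $\mathfrak d$ contains $\bigoplus_i\operatorname{Hom}_O(M_i,N_i)$. Therefore $\chi(O^n,\mathfrak d)\le-\chi(N,M)$.

The map $\theta(y):=y-\pi y\pi^{-1}$ sends $\mathfrak b$ to $\mathfrak n$, and its kernel on $M_n(L)$ is $T$. Thus it induces an injection of $\mathfrak d/(\mathcal L\cap T)$ into $\mathfrak n/\theta(\mathfrak n)$. The determinant of $\theta$ on $\mathfrak n$ is $\prod_{i<j}(1-\alpha_i/\alpha_j)$. The Lemma follows. $\square$

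**2.3. Lemma.** *Let $(S,\mathfrak m)$ be a complete regular local ring of dimension $2$ with algebraically closed residue field. Let $\eta\in\mathfrak m\setminus\{0\}$ be such that $R:=S/(\eta)$ is reduced and its total ring of fractions $K$ is a $\mathbb Q$-algebra. Let $M$ and $N$ be fractional ideals of $R$, i.e., finitely generated $R$-submodules of $K$ that span $K$. Then*
$$\chi\big((N:M),R\big)\ge\chi(N,M),$$
*where $\chi(N,M):=\operatorname{lg}(N/(M\cap N))-\operatorname{lg}(M/(M\cap N))$.*

*Proof:* We use induction on the $\mathfrak m$-adic order $m$ of $\eta$, for all rings $S$ at once. If $m=1$, then $R$ is a discrete valuation ring and equality holds. Let $m\ge2$.

*Step 1: $\eta$ is reducible of order at most $m$.* We write $\eta=\eta_1\eta_2$ with coprime non-units $\eta_i$; both have order less than $m$. Let $R_i:=S/(\eta_i)$ and let $K=K_1\times K_2$ be the corresponding decomposition. Let $e:=\operatorname{lg}(S/(\eta_1,\eta_2))$. We have $\chi(R_1\times R_2,R)=e$.

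Let $M_1:=M\cap K_1$ and let $M_2$ be the image of $M$ in $K_2$. We define $N_1$ and $N_2$ similarly. Then $\chi(N,M)=\chi(N_1,M_1)+\chi(N_2,M_2)$. For $x\in(N_1:M_1)\times(N_2:M_2)$, the map $M\to K/N$ defined by $x$ vanishes on $M_1$ and takes values in $K_1/N_1$. This gives an exact sequence
$$0\to(N:M)\to(N_1:M_1)\times(N_2:M_2)\to\operatorname{Hom}_S(M_2,K_1/N_1).\tag{1}$$

We check that the last module has length $e$. As $M_2$ is a torsion $S$-module of depth $1$, it is the cokernel of an injective square matrix $\psi\in M_a(S)$. By localizing at the primes of height $1$, we see that $\det\psi$ is a unit times $\eta_2$. Thus the transpose $\psi^t$ is bijective on $K_1^a$. By the snake lemma, the last module of (1) is isomorphic to $N_1^a/\psi^tN_1^a$.

The additivity of $\chi$ shows that the lengths of $N_1^a/\psi^tN_1^a$ and of $N_1/\eta_2N_1$ do not depend on the fractional ideal $N_1$. They are equal when $N_1$ is the normalization of $R_1$, which is a product of discrete valuation rings. The second length is $e$ when $N_1=R_1$. So the last module of (1) has length $e$.

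From (1) and the induction hypothesis we now get
$$\chi((N:M),R)\ge\chi((N_1:M_1),R_1)+\chi((N_2:M_2),R_2)\ge\chi(N,M).$$

*Step 2: $\eta$ is irreducible of order $m$.* We construct a finite flat cover of $S$ over which Step 1 applies. Let $x,y$ be regular parameters of $S$ such that $\operatorname{lg}(R/xR)=m$. The normalization $\tilde R$ of $R$ is a discrete valuation ring, finite over $R$ and with the same residue field. In it $x$ has valuation $m$.

Let $z_0$ be a uniformizer of $\tilde R$. The elements $1,z_0,\dots,z_0^{m-1}$ generate the $R$-module $\tilde R$. Therefore $z_0$ is a root of a polynomial
$$E(z)=z^m-x(b_0+b_1z+\dots+b_{m-1}z^{m-1}),\qquad b_i\in S,\quad b_0\in S^\times.$$

We can arrange that $E$ is separable over $K$, as follows. Choose $c,c'\in\mathfrak m$ such that in $\tilde R$ we have $c\ne0$ and $c'=cz_0$. For $t\in\mathbb Z$, the polynomial $E+tx(cz-c')$ has the same shape as $E$. If $E=(z-z_0)E_1$ over $K$, then the new polynomial is $(z-z_0)(E_1+txc)$. As $E_1$ is non-constant and $K$ has characteristic $0$, it is separable for all but finitely many $t$.

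Let $S':=S[z]/(E)$. It is a complete local ring, free of rank $m$ over $S$, with the same residue field. It is regular with parameters $y,z$, because $x$ is a unit times $z^m$. The ring $R':=S'/(\eta)$ is reduced with total ring of fractions $K[z]/(E)$, which is not a field. Thus $\eta$ is reducible in $S'$. Its order in $S'$ is at most $\operatorname{lg}(S'/(\eta,z))=\operatorname{lg}(S/(\eta,x))=m$.

So Step 1 applies to $M\otimes_RR'$ and $N\otimes_RR'$. This flat base change commutes with the formation of $(N:M)$ and multiplies all lengths by $m$. The inequality for $M$ and $N$ follows. $\square$

**2.4. Dieudonné modules.** In this Subsection $\ell=p$. A *Dieudonné lattice* in an $F$-isocrystal $\mathcal N$ over $k$ is a $W$-lattice $M$ stable under $F$ and $V:=pF^{-1}$. The number $D:=\operatorname{lg}(M/FM)$ depends only on $\mathcal N$. The linear map $\pi:=F^f$ has characteristic polynomial in $\mathbb Q_p[x]$, and $v(\det\pi)=fD$. For a linear map $y$ between isocrystals, let $\phi(y):=FyF^{-1}$.

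**2.4.1. Lemma.** *Let $M\subset\mathcal N$ and $N\subset\mathcal N'$ be Dieudonné lattices, with invariants $D$ and $D'$. Suppose that the eigenvalues $\alpha_i$ of $\pi$ on $\mathcal N$ are different from its eigenvalues $\alpha'_j$ on $\mathcal N'$. Then*
$$\log_p\#\operatorname{Hom}_{W,F,V}(M,\mathcal N'/N)=\sum_{i,j}v(\alpha_i-\alpha'_j)-fDD'.$$

*Proof:* Let $H:=\operatorname{Hom}_W(M,N)$ and $n':=\dim\mathcal N'$. For $y\in H[1/p]$ and $z:=y-\phi(y)$, we have $yF-Fy=zF$ and $Vy-yV=Vz$. Thus $y$ defines a homomorphism $M\to\mathcal N'/N$ that commutes with $F$ and $V$ if and only if $z$ belongs to
$$H':=\{z\in H[1/p]\mid z(FM)\subseteq N,\ z(M)\subseteq V^{-1}N\}.$$
The group $H'/H=\operatorname{Hom}_W(M/FM,V^{-1}N/N)$ has order $q^{D(n'-D')}$.

The determinant of $1-\phi$ over $\mathbb Q_p$ equals the determinant of $1-\phi^f$ over $W[1/p]$, which is $\prod_{i,j}(1-\alpha'_j/\alpha_i)$. Its valuation is $\sum_{i,j}v(\alpha_i-\alpha_j')-fDn'$. Our group is isomorphic to $H'/(1-\phi)H$, and the formula follows. $\square$

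Suppose now that $\mathcal N$ is isoclinic of slope $d/a$, where $a=c+d$ and $c,d$ are coprime positive integers. Its dimension is $n=ra$ for an integer $r$, and $D=rd$. For $i,j\in\mathbb Z$, we say that the monomial $F^iV^j$ has *weight* $id+jc$. Let $\tau:=F^cV^{-d}$ and let $\Phi$ be a monomial of weight $1$. The monomials of weight $w$ are the $\Phi^w\tau^t$ with $t\in\mathbb Z$.

A lattice $X$ is *minimal* if it is stable under all monomials of non-negative weight. In this case we have
$$\tau X=X,\qquad FX=\Phi^dX,\qquad pX=\Phi^aX,\qquad\dim_k(X/\Phi X)=r.$$

**2.4.2. Lemma.** *For each Dieudonné lattice $M$ in such an $\mathcal N$, there exist minimal lattices $M^-\subseteq M\subseteq M^+$ such that both $M^+/M$ and $M/M^-$ have length at most $\frac12\big(r^2cd-r(a-1)\big)$.*

*Proof:* Let $M^+$ be the sum of the images of $M$ under all monomials of non-negative weight. It is bounded, because over $\bar k$ the Dieudonné–Manin classification provides a minimal lattice that contains $M$. Thus $M^+$ is a minimal lattice.

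Let $\bar M$ be the image of $M$ in $M^+/\Phi M^+$. The subspaces $\tau^t\bar M$ with $t\in\mathbb Z$ span $M^+/\Phi M^+$. The sums $\bar M+\tau\bar M+\dots+\tau^{s-1}\bar M$ increase strictly with $s$ until they become $\tau$-stable. Therefore any $s$ consecutive translates of $\bar M$ span a subspace of dimension at least $\min(s,r)$.

Let $n_w$ be the number of monomials $F^iV^j$ of weight $w$ with $i,j\ge0$. These monomials preserve $M$, and they are the $\Phi^w\tau^t$ for $n_w$ consecutive values of $t$. So the image of $M\cap\Phi^wM^+$ in $\Phi^wM^+/\Phi^{w+1}M^+$ has dimension at least $\min(n_w,r)$.

We have $n_{w+cd}=n_w+1$. For $0\le w<cd$ we have $n_w\le1$, and $n_w=0$ for exactly $(c-1)(d-1)/2$ values of $w$. Therefore
$$\operatorname{lg}(M^+/M)\le\sum_{w\ge0}\max(0,r-n_w)=cd\,\frac{r(r-1)}2+r\,\frac{(c-1)(d-1)}2=\frac{r^2cd-r(a-1)}2.$$

Duality exchanges $F$ with $V$ and $c$ with $d$, and it preserves minimality. We take $M^-$ to be the dual of $(M^\vee)^+$. $\square$

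**2.4.3. Proposition.** *Suppose that $f\ge2$. Let $\mathcal N$ be an $F$-isocrystal of dimension $n$ on which $\pi$ has distinct eigenvalues $\alpha_1,\dots,\alpha_n$. Let $K:=\mathbb Q_p[\pi]$. For all Dieudonné lattices $M,N\subset\mathcal N$ we have*
$$\operatorname{vol}(N:M)+\chi(N,M)\le e(\mathcal N):=\sum_{i<j}v(\alpha_i-\alpha_j)-f\,\frac{D(D-1)}2.$$

*Proof:* Suppose first that $\mathcal N=\mathcal N_1\oplus\mathcal N_2$, where the summands are non-zero and have no common slope. We define $M_i$ and $N_i$ as in the proof of Lemma 2.3. We get an exact sequence like (1), whose last term is $\operatorname{Hom}_{W,F,V}(M_2,\mathcal N_1/N_1)$. By Lemma 2.4.1, this group has order $p^{e(\mathcal N)-e(\mathcal N_1)-e(\mathcal N_2)}$. Thus the inequality for $\mathcal N$ follows from those for $\mathcal N_1$ and $\mathcal N_2$.

So we can assume that $\mathcal N$ is isoclinic. Then $v(\alpha_i)=fD/n$ for all $i$, and therefore
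$$e(\mathcal N)=e_0+\frac f2D(n-D),\qquad\text{where }e_0:=\sum_{i<j}v(1-\alpha_i/\alpha_j).$$
Let $L$ be a finite extension of $W[1/p]$ that contains all $\alpha_i$. We identify $\mathcal N\otimes_{W[1/p]}L$ with $L^n$ in such a way that $K\otimes_{\mathbb Q_p}L=T$.

Suppose that the slope $d/a$ is neither $0$ nor $1$. Let $X:=M^+$ and $Y:=N^-$, and let
$$\mathcal L_0:=\bigcap_{j\in\mathbb Z}\operatorname{Hom}_W(\Phi^jX,\Phi^jY).$$
The terms of this intersection have period $a$ in $j$. Thus $\mathcal L_0$ contains $\operatorname{Hom}_W(X,\Phi^{a-1}Y)$. As $F$ shifts both chains by $d$, we have $\phi(\mathcal L_0)=\mathcal L_0$. In particular, $\mathcal L_0$ is stable under conjugation by $\pi$.

On $K\otimes_{\mathbb Q_p}W[1/p]$ the map $\phi$ is $1\otimes\sigma$. By Galois descent for the unramified extension $W/\mathbb Z_p$, the intersection of $\mathcal L_0$ with this algebra is $(\mathcal L_0\cap K)\otimes W=(Y:X)\otimes W$. Lemma 2.2, applied to $\mathcal L_0\otimes_WO$, gives
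$$\operatorname{vol}(Y:X)+\chi(Y,X)-r(a-1)\le e_0.$$
We have $(Y:X)\subseteq(N:M)$. Lemma 2.4.2 gives $\chi(N,M)\le\chi(Y,X)+r^2cd-r(a-1)$. Therefore
$$\operatorname{vol}(N:M)+\chi(N,M)\le e_0+r^2cd=e_0+D(n-D).$$
As $f\ge2$, this is at most $e(\mathcal N)$.

If the slope is $0$ or $1$, then $\mathcal L_0:=\operatorname{Hom}_W(M,N)$ already satisfies $\phi(\mathcal L_0)=\mathcal L_0$. The same argument gives the bound $e_0=e(\mathcal N)$. $\square$

**2.5. Theorem.** *Suppose that $P$ is squarefree. Let $\iota:A\to B$ be an isogeny, let $K:=\mathbb Q[\pi]$, and let $\mathcal H:=\{x\in K\mid\iota x\in\operatorname{Hom}(A,B)\}$. Then*
$$\deg(\iota)\,|\operatorname{disc}\mathcal H|^{1/2}\le\Delta(h)^{1/2}.$$

*Proof:* Let $\alpha_1,\dots,\alpha_{2g}$ be the roots of $P$. For a root $\alpha$ and $\bar\alpha:=q/\alpha$, we have $P'(\alpha)=\alpha^{g-1}h'(\alpha+\bar\alpha)(\alpha-\bar\alpha)$. Thus
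$$\Delta(h)=\prod_{i=1}^{2g}\big|h'(\alpha_i+\bar\alpha_i)(\alpha_i-\bar\alpha_i)\big|=q^{-g(g-1)}|\operatorname{disc}P|.\tag{2}$$

Fix a prime $\ell$. If $\ell\ne p$, let $M:=T_\ell(A)$ and $N:=\iota^{-1}T_\ell(B)$. If $\ell=p$, let $N:=\mathbb D(A)$ and let $M$ be the image of $\mathbb D(B)$ in it. By 2.1 (i) and (ii), we have $\mathcal H\otimes\mathbb Z_\ell=(N:M)$ and $v(\deg\iota)=\chi(N,M)$. We claim that
$$\operatorname{vol}(N:M)+\chi(N,M)\le\tfrac12v(\Delta(h)).\tag{3}$$

If $\ell\ne p$, then $\pi$ is an automorphism of $M$ and of $N$. So (3) follows from (2) and from Lemma 2.2 applied to $\mathcal L=\operatorname{Hom}(M,N)\otimes O$.

If $\ell=p$ and $f\ge2$, then (3) follows from (2) and Proposition 2.4.3, as $D=g$.

Let $\ell=p$ and $f=1$. We identify $N[1/p]$ with $K\otimes\mathbb Q_p$. Then $M$ and $N$ are fractional ideals of the reduced ring
$$R:=\mathbb Z_p[F,V]/\big(FV-p,\ h(F+V)\big),$$
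and $\operatorname{vol}(R)=\frac12v(\Delta(h))$. The ring $W(\bar k)[F,V]/(FV-p)$ is regular of dimension $2$. Thus $R\otimes W(\bar k)$ is a finite product of rings to which Lemma 2.3 applies. We get $\operatorname{vol}(R)-\operatorname{vol}(N:M)\ge\chi(N,M)$, which is (3).

As (3) holds for all $\ell$, the positive rational number $\Delta(h)/(\deg(\iota)^2|\operatorname{disc}\mathcal H|)$ is an integer. So it is at least $1$. $\square$

**2.6. Lemma.** *Let $A$ and $B$ have real Weil polynomial $h_0^\mu$, with $h_0$ irreducible. Let $z:=h_0'(\beta)(\pi-\bar\pi)$ if $\pi^2\ne q$, and let $z:=2\pi$ if $\pi^2=q$. Let*
$$\operatorname{Hom}(B,A)^\vee:=\{y\in\operatorname{Hom}(A,B)\otimes\mathbb Q\mid\operatorname{Tr}(xy)\in\mathbb Z\text{ for all }x\in\operatorname{Hom}(B,A)\}.$$
*Then $z\operatorname{Hom}(B,A)^\vee\subseteq\operatorname{Hom}(A,B)$.*

*Proof:* Fix a prime $\ell$. Let $M$ and $N$ be the realizations of $A$ and $B$ at $\ell$, ordered so that $\operatorname{Hom}(A,B)$ maps to the module $H$ of all linear maps $M\to N$. Conjugation by $\pi$ is semisimple on $H[1/\ell]$. Let $\operatorname{pr}$ be the projector onto its fixed space along the other eigenspaces.

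We first check that for each $y\in H$ there exists $y'\in H$ such that
$$z\operatorname{pr}(y)=y'\pi\pm\bar\pi y'.\tag{4}$$
If $\pi^2=q$, we take $y':=y$ and the sign $+$. Otherwise we write
$$\frac{h_0(X)-h_0(Y)}{X-Y}=C(X,Y)=\sum c_{ij}X^iY^j,$$
and we take $y':=\sum c_{ij}\beta^iy\beta^j$ and the sign $-$. Consider the block of $y$ that maps the $\alpha'$-eigenspace of $\pi$ to the $\alpha$-eigenspace. The right hand side of (4) multiplies it by $C(\alpha+\bar\alpha,\alpha'+\bar\alpha')(\alpha'-\bar\alpha)$. This scalar is $0$ if $\alpha'\ne\alpha$, and it is $h_0'(\alpha+\bar\alpha)(\alpha-\bar\alpha)$ if $\alpha'=\alpha$. So (4) holds.

Let $y_0\in\operatorname{Hom}(B,A)^\vee$. By 2.1 (i), $\operatorname{Hom}(B,A)\otimes\mathbb Z_\ell$ is a direct summand of the $\mathbb Z_\ell$-module of all linear maps $N\to M$. So the functional $x\mapsto\operatorname{Tr}(xy_0)$ extends to a $\mathbb Z_\ell$-valued functional on that module.

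If $\ell\ne p$, the extension has the form $x\mapsto\operatorname{tr}(xy)$ with $y\in H$. The trace pairing is non-degenerate, so $y_0=\operatorname{pr}(y)$. By (4) we have $zy_0\in H$.

If $\ell=p$, the extension has the form $x\mapsto\operatorname{Tr}_{W/\mathbb Z_p}\operatorname{tr}(xy)$ with $y\in H$. When $x$ commutes with $F$, this equals $\sum_{t=0}^{f-1}\operatorname{tr}(x\,\phi^t(\operatorname{pr}(y)))$. The element $\sum_t\phi^t(\operatorname{pr}(y))$ commutes with $F$, so it is $y_0$. For $0\le t<f$, both
$$\phi^t(y'\pi)=F^ty'F^{f-t}\qquad\text{and}\qquad\phi^t(\bar\pi y')=V^{f-t}y'V^t$$
belong to $H$. By (4) we again have $zy_0\in H$.

Thus $zy_0$ is integral at every prime. $\square$

## 3. The proof of the Basic Theorem

We keep the notations of Section 2. For the constant polynomial $1$ we put $\delta(1)=\Delta(1)=1$.

**3.1. Two elementary facts.** The first is a case of [Al, Thm. 1.2].

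**(i)** Let $\prod t_j^{e_j}$ be a monomial of top degree that occurs in a non-zero complex polynomial. Then the polynomial is non-zero at some integer point with $0\le t_j\le e_j$ for all $j$.

**(ii)** Let $u_i$ be distinct complex numbers of absolute value $1$, let $w_i\in\{1,2\}$, and let $n:=\sum w_i$. Then $\prod_{i<j}|u_i-u_j|^{w_iw_j}\le n^n$. If all $w_i$ are $1$, then the product is at most $n^{n/2}$.

Indeed, the product in (ii) is the absolute value of a confluent Vandermonde determinant. Its rows are the vectors $(u_i^t)_{0\le t<n}$, together with the vectors $(tu_i^{t-1})_{0\le t<n}$ for those $i$ with $w_i=2$. They have lengths $n^{1/2}$ and at most $n^{3/2}$, so Hadamard's inequality gives (ii).

If $P$ is squarefree and $u_i:=\alpha_i/\sqrt q$, then (2) and (ii) give
$$\Delta(h)=q^{g^2}\prod_{i<j}|u_i-u_j|^2\le(2g)^{2g}q^{g^2}.\tag{5}$$

**3.2. Proof of 1.2 (a).** Let $\iota$, $K$, and $\mathcal H$ be as in Theorem 2.5. We write $K=\prod_{i=1}^sK_i$, where $K_i$ is a totally imaginary field of degree $n_i$. For $x=(x_i)\in K$, let $\|x_i\|$ be the largest absolute value of a conjugate of $x_i$. Let $\Theta:=|\operatorname{disc}\mathcal H|^{1/2}$.

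The image of $\mathcal H$ in $K_i$ is a lattice. So we can choose $\varepsilon>0$ such that $\varepsilon^{2g}<\Theta$ and such that $\|x_i\|>\varepsilon$ whenever $x\in\mathcal H$ and $x_i\ne0$. For a point $t=(t_1,\dots,t_s)$ of the standard simplex, let
$$\mathcal B(t):=\big\{x\in\mathcal H\ \big|\ \|x_i\|\le\varepsilon\,(\Theta/\varepsilon^{2g})^{t_i/n_i}\text{ for all }i\big\}.$$
These inequalities define a polydisc in $K\otimes\mathbb R=\mathbb C^g$ of volume greater than $2^g\Theta$. The covolume of $\mathcal H$ is $2^{-g}\Theta$. By Minkowski's theorem, $\mathcal B(t)\ne\{0\}$.

Let $C_i$ be the set of those $t$ for which some $x\in\mathcal B(t)$ has $x_i\ne0$. The sets $C_i$ cover the simplex. They are closed, as only finitely many elements of $\mathcal H$ are involved. By the choice of $\varepsilon$, the set $C_i$ does not meet the face $t_i=0$. Thus each face is covered by the sets $C_i$ indexed by its vertices. By the lemma of Knaster, Kuratowski, and Mazurkiewicz [KKM], such closed sets have a common point $t$.

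We choose $x^{(1)},\dots,x^{(s)}\in\mathcal B(t)$ with $x_i^{(i)}\ne0$, and we embed each $K_i$ in $\mathbb C$. We apply 3.1 (i) to the polynomial $\prod_i\big(\sum_ja_jx_i^{(j)}\big)$ in the $a_j$. We get integers $a_j\ge0$ with $\sum a_j\le s$ such that $x:=\sum a_jx^{(j)}$ is invertible in $K$. We have $|N_{K/\mathbb Q}(x)|\le s^{2g}\Theta$.

By Theorem 2.5, the isogeny $\iota x$ has degree at most $s^{2g}\deg(\iota)\Theta\le s^{2g}\Delta(h)^{1/2}$. The second inequality of (a) follows from (5) and $s\le g$. $\square$

**3.3. Proof of 1.2 (b).** Fix an isogeny $\iota:A\to B$. By 2.1 (iii), the algebra $\operatorname{End}(A)\otimes\mathbb R$ is a product of copies of $M_n(\mathbb K)$ for some $n$. Here $\mathbb K=\mathbb C$ if $\pi^2\ne q$, and $\mathbb K=\mathbb H$ if $\pi^2=q$. Let $\kappa:=1$ in the first case and $\kappa:=2$ in the second.

Let $U$ be the corresponding sum of copies of $\mathbb K^n$. It is a right module over the corresponding product $Z$ of copies of $\mathbb K$, and $\operatorname{End}(A)\otimes\mathbb R=\operatorname{End}_Z(U)$. Its real dimension is $\nu:=2\kappa g$. An endomorphism $x$ of $A$ acts on $U$ with real determinant $\deg(x)^\kappa$ and real trace $\kappa\operatorname{Tr}(x)$. The same holds for endomorphisms of $A^d$ acting on $U^d$.

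Let $U_A$ and $U_B$ be two copies of $U$. Using $\iota$, we identify
$$\operatorname{Hom}(A,B)\otimes\mathbb R=\operatorname{Hom}_Z(U_A,U_B),\qquad\operatorname{Hom}(B,A)\otimes\mathbb R=\operatorname{Hom}_Z(U_B,U_A).$$
We consider pairs of Euclidean metrics on $U_A$ and $U_B$ that come from $\mathbb K$-Hermitian forms on the summands. We call a pair *admissible* if $|\det\iota|=\deg(\iota)^\kappa$, the determinant being computed in orthonormal bases. For an admissible pair, every isogeny $X:B^d\to A^d$ satisfies
$$|\det X|=\deg(X)^\kappa\ge1.\tag{6}$$
Let $\|\cdot\|$ denote the Hilbert–Schmidt norm.

**3.3.1. Lemma.** *There exists an admissible pair for which every non-zero $x\in\operatorname{Hom}(B,A)$ satisfies $\|x\|\ge1/(2\nu)$.*

*Proof:* We use the following description of the null cone of tuples of matrices, which is a consequence of [Ki] and [DW] (see also [IQS]). Let $x_1,\dots,x_s$ be complex $\nu\times\nu$ matrices. Suppose that for all $d\ge1$ and all $d\times d$ matrices $T_j$ we have $\det(\sum_jT_j\otimes x_j)=0$. Then there exists a subspace $Y$ with $\dim\sum_jx_jY<\dim Y$.

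We start with any admissible pair. Let $\lambda$ be the least norm of a non-zero element of $\operatorname{Hom}(B,A)$, and suppose that $\lambda<1/(2\nu)$. Let $x_1,\dots,x_s$ be all the non-zero elements of norm less than $1/\nu$.

Suppose that for some $d$ the polynomial $\det(\sum T_j\otimes x_j)$ in the entries $t_{j,ab}$ of the $T_j$ is non-zero. It is homogeneous of degree $\nu$ in the variables of each block row, and in those of each block column. By 3.1 (i), it is non-zero at a point with non-negative integer coordinates for which all the sums $\sum_{j,b}t_{j,ab}$ and $\sum_{j,a}t_{j,ab}$ are at most $\nu$. At this point $X:=\sum T_j\otimes x_j$ is an isogeny $B^d\to A^d$. The norms of its blocks add up to less than $1$ in each row and in each column. So its operator norm is less than $1$, which contradicts (6).

Therefore the function $Y\mapsto\dim Y-\dim\sum x_jY$ on subspaces of $U_B\otimes_{\mathbb R}\mathbb C$ has a positive maximum. This function is supermodular, so there is a largest subspace at which the maximum is attained. That subspace is stable under complex conjugation and under $Z^\times$. Thus it comes from a $Z$-submodule $Y$ of $U_B$. Let $Y':=\sum x_jY$ and
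$$\gamma:=(\dim_{\mathbb R}Y-\dim_{\mathbb R}Y')/\nu\ge1/\nu.$$

We multiply the lengths on $Y$, $Y^\perp$, $Y'$, and $Y'^\perp$ by $1$, $\frac12$, $2^\gamma$, and $2^{\gamma-1}$ respectively. By the choice of $\gamma$, the new pair is admissible. The norm of the block $Y\to Y'^\perp$ of a map is multiplied by $2^{\gamma-1}$. The norms of the other three blocks are multiplied by at least $2^\gamma$. The block $Y\to Y'^\perp$ of each $x_j$ is zero.

So the new value of $\lambda$ is at least $\min(2^{1/\nu}\lambda,\,1/(2\nu))$. After finitely many such steps we have $\lambda\ge1/(2\nu)$. $\square$

**3.3.2. End of the proof of 1.2 (b).** We use the metrics of Lemma 3.3.1. Let $\rho\le4g^2$ be the rank of $\operatorname{Hom}(B,A)$. By the transference theorem [Ba, Thm. 2.1], the dual of a Euclidean lattice of rank $\rho$ and minimum $\lambda$ contains $\rho$ independent vectors of length at most $\rho/\lambda$.

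Taking adjoints identifies the Euclidean dual of $\operatorname{Hom}(B,A)$ isometrically with $\kappa^{-1}\operatorname{Hom}(B,A)^\vee$. Thus $\operatorname{Hom}(B,A)^\vee$ contains $\rho$ independent vectors of norm at most $2\kappa\rho\nu\le64g^3$.

The degree is a non-zero homogeneous polynomial of degree $2g$ on $\operatorname{Hom}(A,B)\otimes\mathbb Q$. By 3.1 (i), there exists $y\in\operatorname{Hom}(B,A)^\vee$ with $\deg y\ne0$ and $\|y\|\le128g^4\le(2g)^7$. Then
$$\deg y=|\det y|^{1/\kappa}\le\|y\|^{2g}\le(2g)^{14g}.$$
By Lemma 2.6, $zy$ is an isogeny $A\to B$. If $\pi^2\ne q$, then $\deg z=\Delta(h_0)^\mu$ by (2). If $\pi^2=q$, then $\deg z=(4q)^g$. $\square$

**3.4. Splitting an isogeny class.** Let $h=h_1h_2$, where $h_1,h_2\in\mathbb Z[x]$ are monic and coprime, of degrees $g_1$ and $g_2$. Let $A_1$ and $A_2$ be the abelian subvarieties of $A$ with real Weil polynomials $h_1$ and $h_2$. Let $G_A$ be the finite group scheme $A_1\cap A_2$.

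The isogeny $A\to A/A_2\times A/A_1$ has kernel $G_A$. The isogeny $B_1\times B_2\to B$ has kernel isomorphic to $G_B$. So if $\Gamma$ bounds the order of $G_A$ for all $A$ in the isogeny class, then
$$\delta(h)\le\Gamma^2\,\delta(h_1)\,\delta(h_2).\tag{7}$$

**3.4.1. Lemma.** **(a)** *We can take $\Gamma=\operatorname{Res}(h_1,\tilde h_2)^2$, where $\tilde h_2$ is the product of the distinct irreducible factors of $h_2$.*

**(b)** *If $h_2=x^2-4q$, then we can take $\Gamma=(4q)^{g_1}$.*

**(c)** *If $h_2=x-2t$ with $t=\pm\sqrt q\in\mathbb Z$, then we can take $\Gamma=(4\sqrt q)^{g_1}$. Moreover, $\delta(h_2)\le\sqrt q$.*

*Proof:* In (a), the endomorphism $\tilde h_2(\beta)$ vanishes on $A_2$ and has degree $\operatorname{Res}(h_1,\tilde h_2)^2$ on $A_1$. In (b), the endomorphism $\pi-\bar\pi$ vanishes on $A_2$ and is an isogeny of degree at most $(4q)^{g_1}$ on $A_1$. In both cases $G_A$ lies in the kernel of this isogeny of $A_1$.

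In (c), $A_2$ is a supersingular elliptic curve, and all geometric homomorphisms in its isogeny class are defined over $k$. By Deuring's theory (see [Vo, Ch. 42]), $\operatorname{End}(A_2)$ is a maximal order of the quaternion algebra ramified at $p$ and $\infty$. Moreover, $\operatorname{Hom}(A_2,B_2)$ is a lattice of rank $4$ and covolume $p/4$ for the quadratic form $\deg$. Minkowski's theorem gives $\delta(h_2)\le\sqrt p$.

It remains to show that the order of $G_A$ divides $h_1(2t)$, as $|h_1(2t)|\le(4\sqrt q)^{g_1}$. The endomorphism $\pi-t$ vanishes on $A_2$ and has degree $|t^{g_1}h_1(2t)|$ on $A_1$. This settles the part of $G_A$ prime to $p$.

Let the $p$-part of $G_A$ have order $p^a$. Its Dieudonné module is a quotient of $\mathbb D(A_1)$. It also equals $\mathbb D(A_2)/N$ with $N:=F^a\mathbb D(A_2)$, since the lattices $F^j\mathbb D(A_2)$ are the only Dieudonné sublattices of $\mathbb D(A_2)$. An element $x$ of the maximal order $\operatorname{End}(A_2)\otimes\mathbb Z_p$ kills $\mathbb D(A_2)/N$ if and only if $v(\deg x)\ge a$. These elements form an ideal of index $p^{2a}$.

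By composing the surjection $\mathbb D(A_1)\to\mathbb D(A_2)/N$ with the elements of this order, we get $p^{2a}$ distinct homomorphisms $\mathbb D(A_1)\to N[1/p]/N$. Lemma 2.4.1 gives
$$2a\le2v\big(t^{g_1}h_1(2t)\big)-fg_1=2v(h_1(2t)).\qquad\square$$

**3.5. Proof of 1.2 (c).** For a real Weil polynomial $h$ of degree $g$, let $c(h):=\delta(h)q^{-g^2/2}$.

*Step 1: if $h$ has no root $\pm2\sqrt q$, then $c(h)\le(2g)^{16g}$.* We write $h=h_*\prod_{i=1}^th_i^{\mu_i}$. Here $h_*$ is the product of the irreducible factors of multiplicity one, and the $h_i$ are the other irreducible factors, with $2\le\mu_1\le\dots\le\mu_t$. For $j\ge2$, let
$$r_j:=\prod_{\mu_i\ge j}h_i,\qquad n_j:=\deg r_j.$$
Let $G:=\deg h_*+2n_2$. Then $g=G+\sum_{j\ge3}n_j$.

Using (7) and Lemma 3.4.1 (a), we split off $h_*$, then $h_1^{\mu_1}$, then $h_2^{\mu_2}$, and so on. We apply parts (a) and (b) of the Basic Theorem to the pieces. This gives
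$$\delta(h)\le(2g)^{14g}\,\Delta(h_*)^{1/2}\operatorname{Res}(h_*,r_2)^4\prod_i\Delta(h_i)^{\mu_i}\prod_{i<j}\operatorname{Res}(h_i,h_j)^{4\mu_i}.$$
The definition of $\Delta$ and Formula (5) apply to all squarefree factors of $h$. For two coprime such factors $a$ and $b$ we have $\Delta(ab)=\Delta(a)\Delta(b)\operatorname{Res}(a,b)^4$. So the last inequality reads
$$\delta(h)\le(2g)^{14g}\Big[\Delta(h_*)^{1/2}\operatorname{Res}(h_*,r_2)^4\Delta(r_2)^2\Big]\prod_{j\ge3}\Delta(r_j).$$

By the equality in (5), the bracket equals $q^{G^2/2}\prod_{i<j}|u_i-u_j|^{w_iw_j}$. Here the $\sqrt q\,u_i$ are the distinct roots of $P$, with $w_i=1$ for the simple roots and $w_i=2$ for the others. We have $\sum w_i=2G$. By 3.1 (ii), the bracket is at most $(2g)^{2G}q^{G^2/2}$.

For $j\ge3$ we have $n_j\le n_2\le G/2$. Thus $\sum_{j\ge3}n_j^2\le G(g-G)/2\le(g^2-G^2)/2$. By (5), we get
$$\prod_{j\ge3}\Delta(r_j)\le(2g)^{2(g-G)}q^{(g^2-G^2)/2}.$$
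Multiplying these bounds proves Step 1.

*Step 2: the roots $\pm2\sqrt q$.* Let $h_0$ be an irreducible factor of $h$ with such a root. Let $n_0\in\{1,2\}$ be its degree and let $\mu$ be its multiplicity. We use Subsection 3.4 with $h_2:=h_0^\mu$, so that $g_2=\mu n_0$.

We can take $\Gamma^2\le4^{4n_0g}q^{g_1g_2}$. Indeed, if $\mu\ge2$, then Lemma 3.4.1 (a) gives $\Gamma^2\le(4\sqrt q)^{4n_0g_1}$, and we have $2n_0\le g_2$. If $\mu=1$, then Lemma 3.4.1 (b) or (c) gives $\Gamma^2=16^{g_1}q^{g_1g_2}$.

We also have $c(h_2)\le(2g)^{16g_2}$. For $g_2\ge2$ this follows from part (b) of the Basic Theorem, as $g_2\le g_2^2/2$. For $g_2=1$ it follows from Lemma 3.4.1 (c). Now (7) gives
$$c(h)\le4^{4n_0g}(2g)^{16g_2}c(h_1).$$

The degrees $n_0$ of all such factors $h_0$ add up to at most $2$. After removing them, we apply Step 1 to what is left. We get $c(h)\le4^{8g}(2g)^{16g}=(4g)^{16g}$. $\square$

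**3.6. Proof of 1.2 (d).** We use Deligne's theorem [De]. Ordinary abelian varieties over $k$ are equivalent to pairs $(T,F)$, where $T$ is a free $\mathbb Z$-module of finite rank and $F$ is a semisimple endomorphism with the following properties:

- its complex eigenvalues have absolute value $\sqrt q$;
- half of its $p$-adic eigenvalues are units;
- the map $V:=qF^{-1}$ preserves $T$.

The module $T$ is the first homology group of the canonical lift. So its rank is twice the dimension, and the degree of an isogeny is the order of its cokernel on these modules.

Let $n$ be the least positive integer such that $Q:=q^n$ satisfies $\sqrt Q\ge14g^3$. Let $r:=\lfloor g/n\rfloor$. In 3.6.1 and 3.6.2 we assume that $r\ge1$.

**3.6.1. The traces.** For $1\le j\le r$, let $b_j:=2\cos\big(\frac{2j-1}{r}\,90^\circ\big)$. These numbers are the roots of a monic polynomial with integer coefficients, so $\prod_{i<j}(b_i-b_j)^2\ge1$. The inequality $\sin(x\cdot90^\circ)\ge x$ on $[0,1]$ gives
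$$|b_i-b_j|\ge4/r^2\quad(i\ne j),\qquad2-|b_j|\ge1/r^2.$$

Let $\ell\in\{5,7\}$ be different from $p$. Let $t\in\mathbb F_\ell^\times$ be such that $t^2\ne q$. We choose integers $a_j$ such that
$$|a_j-b_j\sqrt Q|\le7,\qquad a_j\equiv t+q/t\pmod\ell,\qquad p\nmid a_j.$$
This is possible because $p$ does not divide two consecutive terms of a progression modulo $\ell$. As $\sqrt Q\ge14g^3$, we get
$$|a_i-a_j|\ge\Big(1-\frac1{4g}\Big)|b_i-b_j|\sqrt Q,\qquad4Q-a_j^2\ge Q/g^2.\tag{8}$$

**3.6.2. The abelian varieties.** Let $D_n\in\mathbb Z[x]$ be the monic polynomial with $D_n(x+q/x)=x^n+(q/x)^n$. Let $h_j:=D_n-a_j$ and $h:=\prod_jh_j$. Then
$$x^nh_j(x+q/x)=x^{2n}-a_jx^n+Q.$$
These polynomials are separable and pairwise coprime. Their complex roots have absolute value $\sqrt q$, and half of their $p$-adic roots are units.

Let $R:=\mathbb Z[F,V]/(FV-q,h(F+V))$, and let $R_j$ be defined in the same way from $h_j$. By comparing discriminants, we see that the index of $R$ in $\prod R_j$ is
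$$J:=\prod_{i<j}\operatorname{Res}(h_i,h_j)^2=\prod_{i<j}|a_i-a_j|^{2n}.$$
We have $nr(r-1)\le g^2$ and $(1-\frac1{4g})^{g}\ge\frac12$. So (8) gives
$$J\ge2^{-g}q^{n^2r(r-1)/2}.\tag{9}$$

Let $I_j$ be an ideal of finite index in $R_j$. Let $A$ and $B$ be the ordinary abelian varieties of dimension $nr$ that correspond to $R$ and to $\prod I_j$. They are isogenous. An isogeny $A\to B$ is multiplication by an element $(x_j)\in\prod I_j$ which is not a zero divisor. Its degree is
$$J\cdot\prod_{j=1}^r[I_j:x_jR_j].\tag{10}$$

**3.6.3. End of the proof of 1.2 (d).** Suppose first that $n=1$, i.e., that $q\ge196g^6$. Then $r=g$, and $R_j=\mathbb Z[F]/(F^2-a_jF+q)$ is an imaginary quadratic order. Let $\ell^e$ be the largest power of $\ell$ that does not exceed $\frac12(4q-a_j^2)^{1/2}$. By (8), we have $\ell^e\ge\sqrt q/(14g)$.

As $t$ is a simple root of $x^2-a_jx+q$ modulo $\ell$, it lifts to an integer $t_j$ which is a root modulo $\ell^e$. We take
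$$I_j:=\mathbb Z\ell^e+\mathbb Z(F-t_j),$$
which is an ideal of index $\ell^e$. A non-zero $x_j\in I_j$ is either an integer multiple of $\ell^e$, or it has imaginary part of absolute value at least $\frac12(4q-a_j^2)^{1/2}$. In both cases its norm is at least $\ell^{2e}$, and so $[I_j:x_jR_j]\ge\ell^e$. From (9) and (10) we get
$$\delta(A,B)\ge2^{-g}q^{g(g-1)/2}\Big(\frac{\sqrt q}{14g}\Big)^g=(28g)^{-g}q^{g^2/2}.$$

Suppose now that $n\ge2$. Then $q^{n-1}<196g^6$, and thus $Q<196^2g^{12}$. We claim that
$$\delta(g,q)\ge2^{-g}q^{(g^2-3gn)/2}.$$
If $g<2n$, the right hand side is less than $1$ and there is nothing to prove.

If $g\ge2n$, we take $I_j:=R_j$. Let $C$ be the $(g-nr)$-th power of a supersingular elliptic curve. There are no non-zero homomorphisms between $C$ and an ordinary abelian variety. Thus $\delta(A\times C,B\times C)=\delta(A,B)\ge J$. As $n^2r(r-1)\ge(g-n)(g-2n)\ge g^2-3gn$, the claim follows from (9).

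Therefore
$$\delta(g,q)\ge2^{-g}Q^{-3g/2}q^{g^2/2}\ge(2\cdot196^3g^{18})^{-g}q^{g^2/2}\ge(4g)^{-18g}q^{g^2/2}.$$
All parts of the Basic Theorem are now proved. $\square$

**3.6.4. Remark.** The constants $16$ and $18$ have not been optimized. The isogenies that we construct are not required to respect given polarizations.

## References

[AIK] A. Altman, A. Iarrobino, and S. Kleiman, *Irreducibility of the compactified Jacobian*, Real and complex singularities (Oslo, 1976), pp. 1–12, Sijthoff and Noordhoff, 1977.

[Al] N. Alon, *Combinatorial Nullstellensatz*, Combin. Probab. Comput. **8** (1999), pp. 7–29.

[Ba] W. Banaszczyk, *New bounds in some transference theorems in the geometry of numbers*, Math. Ann. **296** (1993), pp. 625–635.

[De] P. Deligne, *Variétés abéliennes ordinaires sur un corps fini*, Invent. Math. **8** (1969), pp. 238–243.

[dJO] A. J. de Jong and F. Oort, *Purity of the stratification by Newton polygons*, J. Amer. Math. Soc. **13** (2000), pp. 209–241.

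[DW] H. Derksen and J. Weyman, *Semi-invariants of quivers and saturation for Littlewood–Richardson coefficients*, J. Amer. Math. Soc. **13** (2000), pp. 467–479.

[GP] R. Griffon and F. Pazuki, *Isogenies of elliptic curves over function fields*, arXiv:2005.02920.

[GR1] É. Gaudron and G. Rémond, *Polarisations et isogénies*, Duke Math. J. **163** (2014), pp. 2057–2108.

[GR2] É. Gaudron and G. Rémond, *Nouveaux théorèmes d'isogénies*, hal-02445032.

[Hi] D. G. Higman, *On orders in separable algebras*, Canad. J. Math. **7** (1955), pp. 509–515.

[HL] E. W. Howe and K. E. Lauter, *New methods for bounding the number of points on curves over finite fields*, arXiv:1202.6308.

[IQS] G. Ivanyos, Y. Qiao, and K. V. Subrahmanyam, *Non-commutative Edmonds' problem and matrix semi-invariants*, Comput. Complexity **26** (2017), pp. 717–763.

[Ki] A. D. King, *Moduli of representations of finite-dimensional algebras*, Quart. J. Math. Oxford **45** (1994), pp. 515–530.

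[KKM] B. Knaster, C. Kuratowski, and S. Mazurkiewicz, *Ein Beweis des Fixpunktsatzes für $n$-dimensionale Simplexe*, Fund. Math. **14** (1929), pp. 132–137.

[KL] D. Kazhdan and G. Lusztig, *Fixed point varieties on affine flag manifolds*, Israel J. Math. **62** (1988), pp. 129–168.

[KP] E. Kırımlı and L. L. Pham, *Small degree isogenies between conjugate principally polarized superspecial abelian surfaces*, arXiv:2609.17330.

[Mc] C. T. McMullen, *Minkowski's conjecture, well-rounded lattices and topological dimension*, J. Amer. Math. Soc. **18** (2005), pp. 711–734.

[Mi] J. S. Milne, *Extensions of abelian varieties defined over a finite field*, Invent. Math. **5** (1968), pp. 63–84.

[MW] D. Masser and G. Wüstholz, *Isogeny estimates for abelian varieties, and finiteness theorems*, Ann. of Math. **137** (1993), pp. 459–472.

[Oo] F. Oort, *Minimal $p$-divisible groups*, Ann. of Math. **161** (2005), pp. 1021–1036.

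[Ph] L. L. Pham, *A uniform bound for the minimal degree of an isogeny between principally polarized superspecial abelian surfaces*, arXiv:2610.12080.

[Re] C. J. Rego, *The compactified Jacobian*, Ann. Sci. École Norm. Sup. **13** (1980), pp. 211–223.

[Ta] J. Tate, *Endomorphisms of abelian varieties over finite fields*, Invent. Math. **2** (1966), pp. 134–144.

[TW] G. Tomanov and B. Weiss, *Closed orbits for actions of maximal tori on homogeneous spaces*, Duke Math. J. **119** (2003), pp. 367–392.

[Va] A. Vasiu, *Level $m$ stratifications of versal deformations of $p$-divisible groups*, J. Algebraic Geom. **17** (2008), pp. 599–641.

[Vi] E. Viehmann, *Moduli spaces of $p$-divisible groups*, J. Algebraic Geom. **17** (2008), pp. 341–374.

[Vo] J. Voight, *Quaternion algebras*, Grad. Texts in Math., Vol. **288**, Springer, 2021.

[WM] W. C. Waterhouse and J. S. Milne, *Abelian varieties over finite fields*, Proc. Sympos. Pure Math., Vol. **20**, pp. 53–64, Amer. Math. Soc., 1971.
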